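\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\bo}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\vr}{\operatorname{vrad}}
\newcommand{\ent}{\operatorname{Ent}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\begin{center}{\it #1}\end{center}\smallskip}

\begin{document}

\title[Stronger sharp affine Sobolev type inequalities]{Stronger sharp affine
Sobolev type inequalities via the volume of the $L_p$ projection body}
\author{Claude}
\date{Autonomous unpublished manuscript}

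\begin{abstract}
We strengthen the sharp affine $L_p$ log-Sobolev, Sobolev and Gagliardo--Nirenberg
inequalities by multiplying the affine energy by a normalized volume product, which
is at most one. The constants and the extremal functions do not change. The
underlying geometric fact is the $L_p$ version of Petty's conjectured projection
inequality. We prove it for $1<p\le3$ in all dimensions $n\ge2$ (with $p\ge21/20$ if
$n=3$) and for $p\le c\sqrt n/\log^3n$. We disprove it for every $p>n+4$.
\end{abstract}

\maketitle

\section{Introduction and previous results}

This paper asks whether the energy in the sharp affine Sobolev type inequalities can
be lowered at no cost in the constants. Its aims are to

\begin{itemize}
\item[$(1)$] prove log-Sobolev, Sobolev and Gagliardo--Nirenberg inequalities for a
smaller affine invariant energy, and find all their extremal functions;
\item[$(2)$] prove the $L_p$ version of Petty's conjectured projection inequality for
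the same exponents;
\item[$(3)$] show that an upper restriction on $p$ is unavoidable.
\end{itemize}

Let $n\ge2$, $p>1$ and $q=p/(p-1)$. Write $\omega_n$ for the volume of the unit ball
$\bo^n$ and $a_p$ for the mean of $|x_1|^p$ over $\s^{n-1}$. A non-zero Sobolev
function $f$ determines a convex body and an affine energy,
\[
L_f=\{\xi\in\R^n:\|\ip{\nabla f}{\xi}\|_p\le1\},\qquad
\mathcal E_p(f)=a_p^{-1/p}\Big(\frac{\omega_n}{\vol(L_f)}\Big)^{1/n}.
\]
One has $\mathcal E_p(f)\le\|\nabla f\|_p$. Zhang \cite{Z} ($p=1$) and Lutwak, Yang
and Zhang \cite{LYZ2} showed that $\mathcal E_p(f)$ can nevertheless replace
$\|\nabla f\|_p$ in the sharp Sobolev inequality. The same is true of the
P\'olya--Szeg\H o principle \cite{CLYZ} and of the log-Sobolev and
Gagliardo--Nirenberg inequalities \cite{HSX,Zhai}. Haddad, Jim\'enez and Montenegro
\cite{HJM} derived the three Sobolev type inequalities, with their equality cases,
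from the $L_p$ Busemann--Petty centroid inequality. Stability estimates of optimal
order for the affine Sobolev inequality have recently been obtained in
\cite{FLZ,FLY}.

All these results concern $\mathcal E_p$. We work instead with
\begin{equation}\label{energy}
\cP_p(f)=a_p^{-1/p}\Big(\frac{\vol(L_f^\circ)}{\omega_n}\Big)^{1/n}
=\Big(\frac{\vol(L_f)\vol(L_f^\circ)}{\omega_n^2}\Big)^{1/n}\mathcal E_p(f),
\end{equation}
where $L_f^\circ$ is the polar body. This energy is also invariant under volume
preserving affine maps. By the Blaschke--Santal\'o inequality,
\[
\cP_p(f)\le\mathcal E_p(f),\quad\text{with equality only if $L_f$ is an ellipsoid.}
\]

For $p=2$ the two energies coincide. For $p=1$, the sharp Sobolev inequality for
$\cP_1$ is a functional form of Petty's conjecture that ellipsoids minimize the
volume of the projection body among bodies of given volume; see Haddad \cite{Ha}.
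That conjecture was settled in 2026, by Chen, Feng, Li, Xi and Xu \cite{CFLXX} for
$n=3$ and by OpenAI \cite{O} for $n\ge4$. Its $L_p$ version was studied by Wang and
Leng \cite{WL}. We know of no earlier proof of it for any $p\ne1,2$.

Call the pair $(n,p)$ \emph{admissible} if $n\ge2$,
\[
1<p\le\max\Big\{3,\ \frac{c_0\sqrt n}{\log^3n}\Big\},\qquad\text{and}\qquad
p\ge\frac{21}{20}\ \text{ when }n=3 .
\]
Here $c_0>0$ is an absolute constant, fixed in Section \ref{sec:prop}. Let
$\mathcal L_{n,p}$, $\mathcal S_{n,p}$ and $\mathcal G_{n,p,\alpha}$ be the best
constants in the Euclidean versions of the inequalities below, that is, with
$\|\nabla f\|_p$ in place of $\cP_p(f)$. For admissible pairs, the next two theorems
strengthen Theorems 1.1, 1.3 and 1.4 of \cite{HJM}.

\begin{theorem}\label{thm:log}
Let $(n,p)$ be admissible. If $f\in W^{1,p}(\R^n)$ and $\|f\|_p=1$, then
\begin{equation}\label{log}
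\ent(|f|^p)=\int|f|^p\log|f|^p\,dx\le
\frac np\log\big(\mathcal L_{n,p}\,\cP_p(f)^p\big).
\end{equation}
Equality holds exactly for the normalized functions $ae^{-|A(x-x_0)|^q}$ with
$a\in\R$, $x_0\in\R^n$ and $A\in GL_n$.
\end{theorem}

\begin{theorem}\label{thm:sob}
Let $(n,p)$ be admissible with $p<n$, and let $f\in L^{np/(n-p)}(\R^n)$ be non-zero
with $\nabla f\in L^p$. Then
\[
\|f\|_{\frac{np}{n-p}}\le\mathcal S_{n,p}\,\cP_p(f).
\]
If moreover $1<\alpha<\frac n{n-p}$, $r=\alpha p$, $m=\alpha(p-1)+1$ and
$f\in L^m$, then
\[
\|f\|_r\le\mathcal G_{n,p,\alpha}\,\cP_p(f)^\theta\|f\|_m^{1-\theta},\qquad
\theta=\frac{np(r-m)}{r(np-m(n-p))}.
\]
Equality holds exactly for $f=a(1+|A(x-x_0)|^q)^{-\beta}$ with $a\neq0$,
$x_0\in\R^n$ and $A\in GL_n$, where $\beta=\frac{n-p}p$ in the first inequality and
$\beta=\frac1{\alpha-1}$ in the second.
\end{theorem}

The proof gives the P\'olya--Szeg\H o principle $\|\nabla f^\star\|_p\le\cP_p(f)$,
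where $f^\star$ is the symmetric decreasing rearrangement of $|f|$. The geometric
counterpart concerns the $L_p$ projection body $\Pi_pK$, normalized by
$\Pi_p\bo^n=\bo^n$.

\begin{theorem}\label{thm:petty}
Let $(n,p)$ be admissible and let $K\subset\R^n$ be a convex body with the origin in
its interior. Then
\begin{equation}\label{petty}
\frac{\vol(\Pi_pK)}{\omega_n}\ge\Big(\frac{\vol(K)}{\omega_n}\Big)^{\frac{n-p}p},
\end{equation}
with equality exactly for origin-symmetric ellipsoids.
\end{theorem}

Together with the Blaschke--Santal\'o inequality, \eqref{petty} implies the $L_p$
Petty projection inequality of \cite{LYZ1}. Unlike the latter, it does not hold for
all $p$.

\begin{theorem}\label{thm:false}
If $n\ge2$ and $p>n+4$, then \eqref{petty} fails for some smooth origin-symmetric
bodies arbitrarily close to the ball, and \eqref{log} fails as well.
\end{theorem}

It is natural to conjecture that \eqref{log} and \eqref{petty} hold for all
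$1<p\le n+4$. We do not prove this. The non-admissible pairs with $p\le n+4$,
including $n=3$ with $1<p<21/20$, are left open.

As in \cite{HJM}, we attach a norm to $f$ and then apply a sharp inequality for that
norm. The choice of the norm follows the scheme devised in \cite{O} for $p=1$:
represent a measure by the gradient of a norm, remove the harmonics of degree two by
Brouwer's theorem, test against a zonal kernel, and control the higher harmonics by
convexity. We add three ingredients. The first is a version of the norm estimate of
\cite{O} that uses the first power of the norm in every dimension, including $2$ and
$3$. The second is a Gaussian positivity argument that allows $p$ to grow with $n$.
The third, used in the plane, is a proof of a conjecture of Tabachnikov \cite{Tab}
(Lemma \ref{lem:tab}). No result of \cite{O} or \cite{CFLXX} is assumed.

Section \ref{sec:not} collects the known facts we use. Section \ref{sec:str} derives
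Theorems \ref{thm:log}--\ref{thm:petty} from a statement about measures, and reduces
that statement to an inequality for two norms, proved in Section \ref{sec:prop}. The
case $n=2$, $p<2$ is treated separately in Section \ref{sec:plane}. Section
\ref{sec:false} contains the counterexample.

\section{Notations and key tools}\label{sec:not}

We refer to \cite{Sch} for convex geometry. The support function, gauge and surface
area measure of a convex body $K$ are $h_K$, $\|\cdot\|_K$ and $S_K$, and
$\vr(K)=(\vol(K)/\omega_n)^{1/n}$. The symbol $\E$ denotes the mean over $\s^{n-1}$.
If $g$ is a norm with unit ball $K$, then $g^*=h_K$ is the dual norm,
$g^*(\nabla g)=1$ almost everywhere, and
\[
\|g\|_{-n}:=(\E g^{-n})^{-1/n}=1/\vr(K).
\]

A Borel measure $\mu$ on $\R^n$ is \emph{non-degenerate} if
$0<\int|\ip xy|^pd\mu(x)<\infty$ for all $y\ne0$. It then defines a convex body
$Z\mu$ by
\[
h_{Z\mu}(y)^p=\frac1{a_p}\int|\ip xy|^p\,d\mu(x).
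\]
Two measures are \emph{equivalent} if they give the same integral to every even,
continuous, $p$-homogeneous function.

If $\mu_f$ is the image of Lebesgue measure under $\nabla f$, then
$\cP_p(f)=\vr(Z\mu_f)$. If $\mu_K$ is the image of the uniform probability on $K$
under $\nabla\|\cdot\|_K$, then $h_K=1$ $\mu_K$-almost everywhere, and for
$p$-homogeneous $\Psi$
\begin{equation}\label{muK}
\int\Psi\,d\mu_K=\frac1{n\vol(K)}\int_{\s^{n-1}}\Psi\,h_K^{1-p}dS_K .
\end{equation}
The $L_p$ projection body is $\Pi_pK=\vr(K)^{n/p}Z\mu_K$. Thus \eqref{petty} says
that $\vr(K)\vr(Z\mu_K)\ge1$.

We use two results of Lutwak \cite{Lu}. The $L_p$ Minkowski inequality states that
\begin{equation}\label{mink}
\|h_M\|_{L^p(\mu_K)}\ge\vr(M)/\vr(K),
\end{equation}
with equality only if $K$ and $M$ are dilates. The solution of the even $L_p$
Minkowski problem implies that, for $p\ne n$, every non-degenerate measure is
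equivalent to a multiple of $\mu_K$ for an origin-symmetric $K$ of volume $\omega_n$.

If $M$ is an origin-symmetric convex body of volume $\omega_n$ and $f$ is as in
Theorem \ref{thm:log} or \ref{thm:sob}, convex symmetrization \cite{AFTL,VS} gives
\begin{equation}\label{PS}
\|\nabla f^\star\|_p\le\|h_M(\nabla f)\|_p .
\end{equation}
The extremal functions of the three Euclidean inequalities are those listed in
Theorems \ref{thm:log} and \ref{thm:sob} with $A$ a multiple of the identity; see
\cite{DD,G,BDK,CNV}.

Let $\cH_k$ be the space of spherical harmonics of degree $k$. The spherical Laplacian
$\Delta_S$ acts on it as $-\lambda_k$, where $\lambda_k=k(k+n-2)$. The component of a
function $u$ in $\cH_k$ is $u_k$, and for even $u$ we put $Qu=u_4+u_6+\cdots$. For
$\beta\ge0$, the kernels $|\ip xy|^\beta$ and $\sgn\ip xy\,|\ip xy|^\beta$ act on
$\cH_j$ as scalars $m_j$. For even and odd $j$ respectively, these satisfy (see
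\cite{Ru})
\begin{equation}\label{mult}
m_{j+2}=\frac{\beta-j}{\beta+j+n}\,m_j .
\end{equation}
Finally, Beckner's hypercontractive inequality \cite{Be} gives
$\|Y\|_m\le(m-1)^{k/2}\|Y\|_2$ for $Y\in\cH_k$ and $m\ge2$. By duality,
\begin{equation}\label{hyper}
\|u_k\|_2\le(m-1)^{k/2}\|u\|_{m/(m-1)} .
\end{equation}

\section{The strategy of proofs}\label{sec:str}

The positive results all follow from one statement.

\begin{theorem}\label{thm:key}
Let $(n,p)$ be admissible and let $\mu$ be non-degenerate. There is an
origin-symmetric convex body $M$ of volume $\omega_n$ such that
\begin{equation}\label{key}
\|h_M\|_{L^p(\mu)}\le\vr(Z\mu),
\end{equation}
and such that either the inequality is strict or $M$ is an ellipsoid.
\end{theorem}

\head{Sharp functional and geometric inequalities}

\begin{proof}[Proof of Theorems \ref{thm:log} and \ref{thm:sob}]
The measure $\mu_f$ is non-degenerate, because $f$ cannot be constant along a
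direction. Theorem \ref{thm:key} and \eqref{PS} give
\[
\|\nabla f^\star\|_p\le\|h_M(\nabla f)\|_p\le\cP_p(f).
\]
The three inequalities follow from their Euclidean versions applied to $f^\star$.

If one of them is an equality, so is \eqref{key}. Then $M=T\bo^n$ with $T\in SL_n$,
and $\|\nabla(f\circ T)\|_p=\|h_M(\nabla f)\|_p=\cP_p(f)$. Hence $f\circ T$ is a
Euclidean extremal. Conversely, the listed functions give equality, since $\cP_p$ is
affine invariant and equals $\|\nabla f\|_p$ for radial $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:petty}]
Theorem \ref{thm:key} and \eqref{mink} give
\[
1/\vr(K)\le\|h_M\|_{L^p(\mu_K)}\le\vr(Z\mu_K).
\]
In the case of equality, $M$ is an ellipsoid and $K$ is a dilate of $M$. Conversely,
$\vr(K)\vr(Z\mu_K)$ is $GL_n$ invariant and equals one for the ball.
\end{proof}

\head{Reduction to an inequality for two norms}

The first lemma solves the even $L_p$ Aleksandrov problem (compare \cite{HLYZ}). We
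include the proof because we need continuous dependence on the measure.

\begin{lemma}\label{lem:rep}
For non-degenerate $\mu$, the functional
\[
F_\mu(g)=\frac1p\int(g^*)^pd\mu+\E\log g
\]
has a unique minimizer $g$ among norms. The measure $\mu$ is equivalent to the
distribution of $\nabla g$ on $\s^{n-1}$.
\end{lemma}

\begin{proof}
Let $g$ attain its minimum and maximum on the sphere at $x_-$ and $x_+$. Then
$g^*(v)\ge|\ip v{x_-}|/\min g$ and $g(x)\ge|\ip x{x_+}|\max g$. Hence
\begin{equation}\label{coer}
F_\mu(g)\ge c_\mu(\min g)^{-p}+\log\max g-C_n,\qquad c_\mu>0 .
\end{equation}
The sublevel sets of $F_\mu$ are therefore compact in $C(\s^{n-1})$, and a minimizer
exists.

Suppose $g'$ and $g''$ are minimizers, and define $g$ by
$2(g^*)^p=(g'^*)^p+(g''^*)^p$. Given $x\ne0$, choose $v$ with $g^*(v)=1$ and
$\ip xv=g(x)$. Then
\[
g(x)^2=\ip xv^2\le g'(x)g'^*(v)\,g''(x)g''^*(v)\le g'(x)g''(x).
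\]
Minimality forces equality for every $x$. Then $g'^*(v)=g''^*(v)=1$ and
$g'(x)=\ip xv=g''(x)$, which proves uniqueness.

Let $g$ be the minimizer and let $\phi$ be even, continuous and $0$-homogeneous on
$\R^n\setminus\{0\}$. The norms
\[
g^{(t)}(x)=\max_{g^*(v)=1}\ip xve^{-t\phi(v)}
\]
have duals at most $g^*e^{t\phi}$. So
$\frac1p\int(g^*)^pe^{pt\phi}d\mu+\E\log g^{(t)}$ is minimal at $t=0$. Where $g$ is
differentiable, the only maximizer at $t=0$ is $v=\nabla g(x)$, and hence
$\partial_t\log g^{(t)}(x)|_{t=0}=-\phi(\nabla g(x))$. The difference quotients are
bounded by $\|\phi\|_\infty$. It follows that
$\int\phi\,(g^*)^pd\mu=\E\phi(\nabla g)$. Since $g^*(\nabla g)=1$, this is the
asserted equivalence.
\end{proof}

\begin{lemma}\label{lem:pos}
There is $T\in SL_n$ such that the norm $g$ associated by Lemma \ref{lem:rep} with
the image of $\mu$ under $T$ satisfies $g_2=0$.
\end{lemma}

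\begin{proof}
For a symmetric traceless matrix $S$, let $g$ be the norm associated with the image
of $\mu$ under $e^S$. It depends continuously on $S$, by uniqueness and because
\eqref{coer} is locally uniform in $S$. Put
\[
\Sigma(S)=n\,\E[\nabla g\otimes x]/\E g-\mathrm{Id}.
\]
By \eqref{split} below, the part of degree one of $\nabla g$ is
$(\E g)x+\frac{n+1}{n+2}\nabla P$, where $P$ is the harmonic quadratic form extending
$g_2$. So $\Sigma(S)$ is symmetric, traceless and continuous in $S$, and it vanishes
exactly when $g_2=0$.

Let $S\neq0$ have extreme eigenvalues $s_-<0<s_+$, with unit eigenvectors
$\theta_\pm$. By Lemma \ref{lem:rep}, $\|\ip{\nabla g}{\theta_\pm}\|_p$ is comparable
to $e^{s_\pm}$, with constants independent of $S$. Also
$|\nabla g|\le\max g\le\E g/a_1$. Therefore
\[
\ip{\Sigma(S)\theta_-}{\theta_-}\le Ce^{s_--s_+}-1<0
\]
on a large sphere $|S|=R$. On that sphere, $\Sigma(S)$ is thus never a negative
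multiple of $S$. If $\Sigma$ had no zero in $|S|\le R$, the map
$S\mapsto-R\,\Sigma(S)/|\Sigma(S)|$ would have no fixed point there, contrary to
Brouwer's theorem.
\end{proof}

For norms $g$ and $h$, define
\[
\cB(g,h)=\frac1{a_p}\,\E_x\E_y\Big[\sgn\ip xy\,|\ip xy|^{p-1}
\ip{\nabla g(x)}{\nabla h(y)}\Big].
\]

\begin{prop}\label{prop}
Let $(n,p)$ be admissible, with $p\ge2$ if $n=2$. If $g,h$ are norms and $g_2=0$,
then
\[
\cB(g,h)\ge\|g\|_{-n}\|h\|_{-n}.
\]
The inequality is strict unless $g$ and $h$ are constant on $\s^{n-1}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:key} when $n\ge3$ or $p\ge2$]
The statement is invariant under $SL_n$. We may therefore assume that the norm $g$ of
Lemma \ref{lem:rep} has $g_2=0$. Let $h=\|\cdot\|_{Z\mu}$. For almost every $y$,
\[
\E_x|\ip{\nabla g(x)}{\nabla h(y)}|^p=a_p\,h_{Z\mu}(\nabla h(y))^p=a_p .
\]
H\"older's inequality gives $\cB(g,h)\le1$. By Proposition \ref{prop},
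$\|g\|_{-n}\le\vr(Z\mu)$, strictly unless $g$ is constant on the sphere. Take
$M=\{g\le\|g\|_{-n}\}$. This body has volume $\omega_n$, and $h_M=\|g\|_{-n}\,g^*$.
Since $\int(g^*)^pd\mu=1$, the theorem follows.
\end{proof}

\section{Proof of Proposition \ref{prop}}\label{sec:prop}

\head{The multipliers}

\begin{lemma}\label{lem:mult}
Let $T$ be a bounded operator on $L^2(\s^{n-1})$ that acts on $\cH_j$ as a scalar
$s_j$, and apply it to vector fields coordinatewise. For norms $g$ and $h$,
\[
\E\ip{T\nabla g}{\nabla h}=s_1\,\E g\,\E h+\sum_{k=2,4,\dots}
(A_ks_{k-1}+B_ks_{k+1})\,\E[g_kh_k],
\]
where
\[
A_k=\frac{k(k+n-1)^2}{2k+n-2},\qquad B_k=\frac{(k-1)^2(k+n-2)}{2k+n-2},\qquad
A_k+B_k=1+\lambda_k .
\]
\end{lemma}

\begin{proof}
Let $P$ be a harmonic homogeneous polynomial of degree $k\ge2$. The field
$R_P=Px-|x|^2\nabla P/(2k+n-2)$ has harmonic coordinates of degree $k+1$. On the
sphere,
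\begin{equation}\label{split}
\nabla(|x|^{1-k}P)=\frac{k+n-1}{2k+n-2}\nabla P-(k-1)R_P .
\end{equation}
We have $\E|\nabla P|^2=k(2k+n-2)\E P^2$, and consequently
$\E|R_P|^2=\frac{k+n-2}{2k+n-2}\E P^2$. If $\tilde P$ is harmonic and homogeneous of
degree $k+2$, then $\E\ip{R_P}{\nabla\tilde P}=(k+2)\E[P\tilde P]=0$. So different
degrees do not interact. The formula follows by polarization, since the expansions of
the Lipschitz functions $g,h$ converge in $W^{1,2}(\s^{n-1})$.
\end{proof}

For the kernel of $\cB$ we have $s_1=1$ and, by \eqref{mult},
$s_{k+1}=\frac{p-k}{n+p+k-2}s_{k-1}$. Hence, when $g_2=0$,
\begin{equation}\label{B}
\cB(g,h)=\E g\,\E h+\sum_{k\ge4}t_k\,\E[g_kh_k],\qquad
t_k=s_{k-1}\Big(kn+\frac{p(k-1)^2}{n+p+k-2}\Big).
\end{equation}
In particular $|t_k|\le k(n+p)|s_{k-1}|$. If $1\le p\le3n$ and $k\ge6$, then
$(k+2)|p-k|\le k(n+p+k-2)$, as one sees by treating $k\ge p$ and $k<p$ separately.
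So $k|s_{k-1}|$ does not increase from $k=6$ on. For $1\le p\le 3n$ we obtain
\begin{equation}\label{tk}
t_4=\frac{p-2}{n+p}\Big(4n+\frac{9p}{n+p+2}\Big),\qquad
|t_k|\le\frac{6|p-2||p-4|}{n+p+2}\quad(k\ge6).
\end{equation}

\head{An estimate for norms}

The following splitting is adapted from \cite{O}. For $z>0$ let
\[
\Phi(z)=z-1+\frac{z^{-n}-1}n,\quad H=\Phi\,\mathbf 1_{\{z>1\}},\quad G=z-1-H,\quad
J(z)=\int_1^z(H')^2 .
\]
The function $\Phi$ is positive for $z\ne1$. For $z\le1$ we have $H=J=0$ and
\begin{equation}\label{left}
2\Phi(z)\ge(n+1)(z-1)^2,
\end{equation}
because $\Phi''\ge n+1$ there. For $z>1$,
\[
G=\frac{1-z^{-n}}n,\qquad J=z-1-2G+\frac{1-z^{-2n-1}}{2n+1}.
\]

Let $g$ be a norm with $\|g\|_{-n}=1$, and write $H,G,J$ also for their compositions
with $g$. Put $D=\E g-1=\E\Phi(g)$. Then $0\le\E H\le D$, and $D=0$ only if $g=1$ on
the sphere. By convexity, $\Delta_Sg+(n-1)g$ is a non-negative measure. Testing it
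against the non-negative Lipschitz function $J(g)$ gives
$\E|\nabla_SH|^2\le(n-1)\E[gJ]$, that is,
\begin{equation}\label{conv}
\sum_k\ell_k\|H_k\|_2^2\le\E[gJ],\qquad\ell_k=\frac{\lambda_k}{n-1}.
\end{equation}

For $z>1$ we have $\Phi-J=\int_1^z\Phi'G'\ge\frac n2G^2$, since $\Phi'\ge nG$. We
also have $zJ-H^2=(1+G)\Phi-z(\Phi-J)$ and $G\le1/n$. Together with \eqref{left},
this shows that $zJ-H^2+\frac n2G^2\le(1+\frac1n)\Phi$ for all $z>0$. Inserting this
in \eqref{conv} gives
\begin{equation}\label{basic}
\sum_{k\ge2}(\ell_k-1)\|H_k\|_2^2+\frac n2\|G\|_2^2\le D\Big(1+\frac1n+D\Big).
\end{equation}

\begin{lemma}\label{lem:norm}
Every norm with $\|g\|_{-n}=1$ satisfies $w_n\|Qg\|_2^2\le(\E g)^2-1$, where
\[
w_n=n+1-\frac{(n-1)(2n+3)^2}{3(n+3)(n+8)}\quad(2\le n\le11),\qquad
w_n=\frac{4n+1}{n+1}\quad(n\ge12).
\]
\end{lemma}

\begin{proof}
\emph{Case $n\le11$.} Let $W(u,v)=(n+1)u^2-\frac23(2n+3)uv+\frac n3v^2$. We claim
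that
\[
R(z):=2\Phi-W(z-1,H)-zJ\ge0 .
\]
For $z\le1$ this is \eqref{left}. For $z>1$ and $y=1/z$, substitution gives
\[
R=\frac{(z-1)(1+2y^n)}3-\frac{(1-y^n)^2}{3n}-\frac{z-y^{2n}}{2n+1}.
\]
So $R(1)=0$, and by the inequality of arithmetic and geometric means
\[
R'(z)=\frac{2(n-1)}3(1-y)\Big(\frac{1+y+\dots+y^{2n}}{2n+1}-y^n\Big)\ge0 .
\]
This proves the claim. With \eqref{conv} and Parseval's identity, it yields
\[
W(D,\E H)+\sum_{k\ge2}\E\big[W(g_k,H_k)+\ell_kH_k^2\big]\le2D .
\]
Since $W(D,\cdot)$ decreases on $[0,D]$, the first term is at least $W(D,D)=-D^2$.
Minimizing over $v$ shows that
\[
W(u,v)+\ell_kv^2\ge\Big(n+1-\frac{(2n+3)^2}{3n+9\ell_k}\Big)u^2 .
\]
For $k=2$ the coefficient is non-negative when $n^3\le10n^2+18n+9$, which holds for
$n\le11$. For $k\ge4$ it is at least $w_n$. Hence $w_n\|Qg\|_2^2\le2D+D^2$.

\emph{Case $n\ge12$, $D\le1/2$.} We have $\|Qg\|_2\le\|QH\|_2+\|G\|_2$. By
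\eqref{basic} and the Cauchy--Schwarz inequality,
\[
\|Qg\|_2^2\le\Big(\frac{n-1}{3(n+3)}+\frac2n\Big)D\Big(1+\frac1n+D\Big)
\le\frac{n+3}{3n}\cdot\frac{3n+2}{5n}\,D(2+D).
\]
This suffices, because $(4n+1)(n+3)(3n+2)\le15n^2(n+1)$ for $n\ge12$.

\emph{Case $n\ge12$, $D>1/2$.} Now $(\E g)^2-1\ge\frac59(\E g)^2$, so it is enough to
prove $\|Qg\|_2^2\le\frac5{36}(\E g)^2$. Let $\hat g(j)$ be the Fourier coefficients
of $g$ on a uniformly random great circle. They vanish for odd $j$. As $g''+g\ge0$ on
the circle, $|\hat g(j)|\le\hat g(0)/(j^2-1)$ for even $j\ne0$. Hence
\begin{equation}\label{circle}
\sum_{|j|\ge4}|\hat g(j)|^2\le\Big(\frac{\pi^2}8-\frac{11}9\Big)\hat g(0)^2
\le0.0115\,\hat g(0)^2 .
\end{equation}

By the Funk--Hecke formula, the mean of $|\hat g(j)|^2$ is
$\sum_k\pi_{k,j}\|g_k\|_2^2$. Here $\pi_{k,j}$ are the Fourier coefficients of the
normalized Gegenbauer polynomial $C_k^\nu(\cos\theta)/C_k^\nu(1)$, with
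$\nu=\frac{n-2}2$. By \cite[(4.9.19)]{Sz},
\[
\pi_{k,2i-k}=\binom ki\frac{(\nu)_i(\nu)_{k-i}}{(2\nu)_k},
\]
which is the average of $\binom kis^i(1-s)^{k-i}$ over the beta law with parameters
$(\nu,\nu)$. For even $k$ the central binomial probability is largest at $s=1/2$. For
even $k\ge4$ the same is true of the sum of the three central probabilities. Thus
$\pi_{k,0}\le\frac12$ for $k\ge2$, and $\sum_{|j|\ge4}\pi_{k,j}\ge\frac18$ for
$k\ge4$.

Testing $\Delta_Sg+(n-1)g\ge0$ against $g$ and using $\ell_2\ge2$ gives
$\sum_{k\ge2}\|g_k\|_2^2\le(\E g)^2$. So the mean of $\hat g(0)^2$ is at most
$\frac32(\E g)^2$. Averaging \eqref{circle}, we conclude that
$\|Qg\|_2^2\le12\cdot0.0115\,(\E g)^2<\frac5{36}(\E g)^2$.
\end{proof}

We now prove Proposition \ref{prop}. By homogeneity, assume
$\|g\|_{-n}=\|h\|_{-n}=1$.

\head{Exponents $p\le3$}

We first check that $\tau:=\sup_{k\ge4}|t_k|/w_n<1$. We have
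\[
w_2=\tfrac{401}{150},\quad w_3=\tfrac{35}{11},\quad w_4=\tfrac{299}{84},\quad
w_5=\tfrac{23}6,\quad w_n>4\ \ (6\le n\le11).
\]
For $k\ge6$, \eqref{tk} gives $|t_k|\le3$ if $n\ge3$, and $|t_k|\le1$ if $n=2$ and
$2\le p\le3$. The quantity $|t_4|$ decreases for $p\in[1,2]$ and increases for
$p\in[2,3]$, so only the endpoints matter.
\begin{itemize}
\item At $p=3$ it is $\frac{83}{35}$ for $n=2$, $\frac{41}{16}$ for $n=3$, and less
than $\frac{4n}{n+1}$ for $n\ge4$.
\item At $p=1$ and for $n\ge4$ it is $\frac{4n+9/(n+3)}{n+1}$.
\item At $p=\frac{21}{20}$ and for $n=3$ it is $\frac{31179}{9801}$, while
$w_3=\frac{31185}{9801}$.
\end{itemize}
Each of these values is less than $w_n$.

Write $\E g=\cosh a$ and $\E h=\cosh b$ with $a,b\ge0$. By \eqref{B} and Lemma
\ref{lem:norm},
\[
\cB(g,h)\ge\cosh a\cosh b-\tau\sinh a\sinh b
=\cosh(a-b)+(1-\tau)\sinh a\sinh b\ge1 .
\]
Equality forces $a=b=0$, that is, $g=h=1$ on the sphere.

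\head{Exponents $3<p\le c_0\sqrt n/\log^3n$}

Here $t_4$ has order $p$, and Lemma \ref{lem:norm} is too weak. However, $t_4$ is
positive, so only a lower bound for $\E[g_4h_4]$ is needed. Below, $C$ denotes
absolute constants. Put
\[
\delta=\max\Big\{1-\frac1{\E g},\,1-\frac1{\E h}\Big\},\qquad
\beta_k=\frac{\E[g_kh_k]}{\E g\,\E h}.
\]
If $\delta=0$, both norms are Euclidean and $\cB(g,h)=1$. Suppose $\delta>0$. Since
$\E g\,\E h\ge1/(1-\delta)$, it suffices by \eqref{B} to prove
\begin{equation}\label{goal}
\sum_{k\ge4}t_k\beta_k>-\delta .
\end{equation}

\emph{Step 1: the size of $\beta_k$.} By \eqref{basic} and $\E H\le D$, the functions
$\tilde G=G/\E g$ and $\tilde H=H/\E g$ satisfy
\[
\|\tilde G\|_2^2\le4\delta/n,\qquad\|\tilde H\|_1\le\delta,\qquad
\|\tilde H\|_2^2\le2\delta .
\]
Let $\Lambda=1+\log(1/\delta)$ and $m=\Lambda+1$. H\"older's inequality gives
$\|\tilde H\|_{m/(m-1)}\le2^{1/m}\delta^{1-1/m}\le C\delta$. Then \eqref{hyper} gives
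$\|\tilde H_k\|_2\le C\delta\Lambda^{k/2}$. The same bounds hold for $h$. Since
$g_k=G_k+H_k$ for $k\ge2$, we get
\begin{equation}\label{beta}
\sum_{k\ge4}|\beta_k|\le C\delta,\qquad
|\beta_k|\le C\Big(\frac\delta n+\delta^2\Lambda^k\Big).
\end{equation}

\emph{Step 2: positivity.} Let $X,Y$ be jointly Gaussian standard vectors in $\R^n$
with cross-covariance $\rho\,\mathrm{Id}$, $0<\rho<1$, and let $\mathbf E$ denote
expectation. Then
\begin{equation}\label{pos}
\mathbf E\ip{\nabla g(X)}{\nabla h(Y)}\ge0 .
\end{equation}
To see this, mollify $g$ and $h$ with an even non-negative kernel. The left side then
vanishes at $\rho=0$, and its derivative in $\rho$ is
$\mathbf E\operatorname{tr}(\nabla^2g(X)\nabla^2h(Y))\ge0$. Bounded convergence of
the gradients gives \eqref{pos}. This is the argument behind Hu's correlation
inequality \cite{Hu}.

The bilinear form $\mathbf E[u(X/|X|)v(Y/|Y|)]$ is rotation invariant, so it acts on
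$\cH_j$ as a scalar $\sigma_j$. For $u\in\cH_j$, the function $u(X/|X|)$ is
orthogonal to all polynomials of degree less than $j$. Its Hermite expansion therefore
shows that $0\le\sigma_j\le\rho^j$. For $j=3$, projecting on the harmonic cubic that
extends $u$ gives
\[
\sigma_3\ge\rho^3\frac{(\mathbf E|X|^3)^2}{\mathbf E|X|^6}
\ge\frac{\rho^3n^2}{(n+2)(n+4)}\ge\frac{\rho^3}6 .
\]
Now expand \eqref{pos} by Lemma \ref{lem:mult}. Using $g_2=0$, $A_4\ge4n$ and
$1+\lambda_k\le nk^2$, we obtain
\[
-\beta_4\le C\Big(\frac1{n\rho^2}+\sum_{k\ge6}k^2\rho^{k-4}|\beta_k|\Big).
\]
If $\rho\Lambda\le1/2$, this and \eqref{beta} give
\begin{equation}\label{b4}
-\beta_4\le C\Big(\frac1{n\rho^2}+\frac\delta n+\rho^2\delta^2\Lambda^6\Big).
\end{equation}

\emph{Step 3: conclusion.} We claim that $-\beta_4\le C\delta\,n^{-1/2}\log^3n$. If
$\delta\le1/n$, this follows from \eqref{beta}, since
$\delta\Lambda^4\le C\sqrt\delta$. Otherwise $\Lambda\le C\log n$, and there are two
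cases. If $\delta\Lambda\le4/\sqrt n$, the claim again follows from \eqref{beta}. If
$\delta\Lambda>4/\sqrt n$, it follows from \eqref{b4} with
$\rho^2=(\sqrt n\,\delta\Lambda^3)^{-1}$, which satisfies $\rho\Lambda\le1/2$.

For small $c_0$ we have $p\le\sqrt n$. Then \eqref{tk} gives $0<t_4\le4p$, and
$|t_k|\le6p^2/n$ for $k\ge6$. Hence
\[
\sum_{k\ge4}t_k\beta_k\ge-C\Big(\frac{p\log^3n}{\sqrt n}+\frac{p^2}n\Big)\delta
\ge-C(c_0+c_0^2)\delta .
\]
We fix $c_0$ so small that this implies \eqref{goal}. Proposition \ref{prop} is
proved. \qed

\section{Proof of Theorem \ref{thm:key} for $n=2$ and $1<p<2$}\label{sec:plane}

Write $[x,y]=\det(x,y)$. The next lemma is Conjecture 3 of Tabachnikov \cite{Tab}, who
proved a local version. Our use of Jensen's inequality on intervals is inspired by the
approach of Calvez and Carrillo \cite{CC} to the logarithmic
Hardy--Littlewood--Sobolev inequality.

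\begin{lemma}\label{lem:tab}
Let $\gamma:\R\to\R^2\setminus\{0\}$ be Lipschitz, with $\gamma(t+\pi)=-\gamma(t)$
and $[\gamma,\gamma']=1$ almost everywhere. Suppose that $\gamma$ winds once around
the origin on $[0,2\pi]$. Then, for $0<\alpha<\pi$,
\[
I(\alpha):=\frac1\pi\int_0^\pi[\gamma(t),\gamma(t+\alpha)]\,dt\ge\sin\alpha,
\]
with equality only if $\gamma$ is an ellipse.
\end{lemma}

\begin{proof}
Rotate so that $\gamma(0)$ lies on the positive first axis. The polar angle of
$\gamma$ has derivative $|\gamma|^{-2}$. So on $(0,\pi)$ the second coordinate can be
written $\gamma_2(t)=e^{u(t)}\sin t$, with $u$ bounded and continuous. Since
$(-\gamma_1/\gamma_2)'=\gamma_2^{-2}$, for $0<a<b<\pi$ we have
\[
\frac{[\gamma(a),\gamma(b)]}{\sin(b-a)}=e^{u(a)+u(b)}\int_a^be^{-2u}\,dm_{a,b},
\qquad dm_{a,b}=\frac{\sin a\sin b}{\sin(b-a)}\,\frac{dt}{\sin^2t}.
\]
The measure $m_{a,b}$ is a probability on $(a,b)$. By Jensen's inequality,
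\begin{equation}\label{jensen}
\log\frac{[\gamma(a),\gamma(b)]}{\sin(b-a)}\ge u(a)+u(b)-2\int_a^bu\,dm_{a,b}.
\end{equation}
Integrate this in $a$ over the two families
\[
b=a+\alpha,\ \ 0<a<\pi-\alpha,\qquad\text{and}\qquad
b=a+\pi-\alpha,\ \ 0<a<\alpha,
\]
and add the results. In the second family
$[\gamma(a),\gamma(b)]=[\gamma(b),\gamma(b+\alpha)]$, so the left sides add up to
$\int_0^\pi\log([\gamma(t),\gamma(t+\alpha)]/\sin\alpha)\,dt$. The terms $u(a)+u(b)$
add up to $2\int_0^\pi u$.

For the last term, let $V(t)$ be the integral of $\sin a\sin b\,da$ over the members
of both families with $a<t<b$. Then $V(0)=0$, and differentiating the limits of
integration gives
\[
V'(t)=\sin t\,\big(\sin(t+\alpha)-\sin(t-\alpha)\big).
\]
Thus $V(t)=\sin\alpha\sin^2t$. The measures $m_{a,b}$ therefore add up to Lebesgue
measure on $(0,\pi)$, and the right sides of \eqref{jensen} add up to zero. Concavity
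of the logarithm now gives $I(\alpha)\ge\sin\alpha$.

In the case of equality, $u$ is constant on almost every interval $(a,a+\alpha)$, and
hence on $(0,\pi)$. Both coordinates of $\gamma$ are then linear combinations of
$\sin t$ and $\cos t$.
\end{proof}

For origin-symmetric convex bodies $K,L$ of area $\pi$, put
\[
N(K,L)=\frac1{a_p}\iint|[x,y]|^p\,d\mu_K(x)\,d\mu_L(y).
\]
We first show that $N(K,K)\ge1$, strictly unless $K$ is an ellipse. Parametrize
$\partial K$ as in Lemma \ref{lem:tab}. Up to a quarter turn, $\mu_K$ is the
distribution of $\gamma'(t)$ for uniform $t\in[0,2\pi]$. The function $I$ is of class
$C^2$, it vanishes at $0$ and $\pi$, and
\[
-I''(\alpha)=\frac1\pi\int_0^\pi[\gamma'(t),\gamma'(t+\alpha)]\,dt .
\]
The function $\kappa=\sin^{p-1}$ has $\kappa''<0$ on $(0,\pi)$. Integrating by parts
twice, with boundary terms that vanish because $p>1$, we get
\[
\frac1\pi\int_0^\pi(-I'')\,\kappa-a_p=\frac1\pi\int_0^\pi(I-\sin)(-\kappa'')\ge0 .
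\]
The inequality is strict unless $K$ is an ellipse. By H\"older's inequality,
$\frac1\pi\int_0^\pi(-I'')\kappa\le a_pN(K,K)^{1/p}$, and the assertion follows.

Next, \eqref{mult} shows that for $p<2$ all the non-constant Fourier coefficients of
$|\sin\theta|^p$ are non-positive, and that they are summable. By \eqref{muK},
$N(K,L)=b_Kb_L-\ip{v_K}{v_L}$ for certain numbers $b_K,b_L>0$ and vectors $v_K,v_L$
in a Hilbert space. We have just shown that $b_K^2\ge1+|v_K|^2$, and likewise for
$L$. By the Cauchy--Schwarz inequality, $N(K,L)\ge1$, strictly unless $K$ is an
ellipse.

Now let $\mu$ be non-degenerate. By the even $L_p$ Minkowski problem and homogeneity,
we may assume $\mu=\mu_K$ with $K$ origin-symmetric of area $\pi$. Take $M=K$, so that
$\|h_M\|_{L^p(\mu)}=1$. Let $L=Z\mu/\vr(Z\mu)$ and let $L'$ be its image under a
quarter turn. Then
\[
\vr(Z\mu)^p=\int h_{Z\mu}^p\,d\mu_L=N(K,L')\ge1,
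\]
strictly unless $M$ is an ellipse. This completes the proof of Theorem \ref{thm:key}.
\qed

\section{Proof of Theorem \ref{thm:false}}\label{sec:false}

Fix $Y\in\cH_4$ with $\E Y^2=1$, and put $\nu=\lambda_4+p-n=3n+p+8$. Below,
$R_\varepsilon$ denotes various functions of mean zero that stay bounded in $C^2$ as
$\varepsilon\to0$.

If $u$ is small in $C^2$, the body with support function $1+u$ has volume
\[
\omega_n\Big(1+n\,\E u+\frac n2\,\E\big[(n-1)u^2-|\nabla_Su|^2\big]
+O(\|u\|_{C^2}^3)\Big).
\]
It follows that, for fixed $s\in\R$,
\begin{equation}\label{exp}
h_L^p=1+ps\varepsilon Y+\varepsilon^2R_\varepsilon\quad\Longrightarrow\quad
\vr(L)=1-\frac\nu2s^2\varepsilon^2+O(\varepsilon^3).
\end{equation}

For small $\varepsilon$, define a smooth origin-symmetric convex body $K$ by
$h_K^p=1+p\varepsilon Y$ on the sphere. By \eqref{muK}, $\mu_K$ is equivalent to a
measure on the sphere whose density $\varphi$ with respect to the uniform probability
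is proportional to $h_K^{1-p}\det(\nabla_S^2h_K+h_K\mathrm{Id})$. Thus
\[
\varphi=(\E\varphi)\,(1-\nu\varepsilon Y+\varepsilon^2R_\varepsilon).
\]
The identity $\E[h_K^p\varphi]=1$ gives
$(\E\varphi)^{1/p}=1+\nu\varepsilon^2+O(\varepsilon^3)$. By \eqref{mult}, the kernel
$|\ip xy|^p/a_p$ acts on $\cH_4$ as $\frac{p(p-2)}{(n+p)(n+p+2)}$. Hence
\[
h_{Z\mu_K}^p=(\E\varphi)\,(1-p\eta\varepsilon Y+\varepsilon^2R_\varepsilon),
\]
where
\[
\eta=\frac{(p-2)(3n+p+8)}{(n+p)(n+p+2)}=1+\frac{(n+4)(p-n-4)}{(n+p)(n+p+2)}.
\]
Applying \eqref{exp} to both bodies, we find
\[
\vr(K)\vr(Z\mu_K)=1+\frac\nu2(1-\eta^2)\varepsilon^2+O(\varepsilon^3).
\]
If $p>n+4$, then $\eta>1$, and \eqref{petty} fails for small $\varepsilon\ne0$.

Finally, dilate such a $K$ to have volume $\omega_n$. Let $f_0=\phi(|x|)$ be a
normalized extremal of the Euclidean log-Sobolev inequality, and let
$f=\phi(\|x\|_K)$. The two functions are equimeasurable, so they have the same norm
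and entropy. Polar coordinates give
\[
\cP_p(f)=\|\nabla f_0\|_p\,\vr(Z\mu_K)<\|\nabla f_0\|_p .
\]
Thus $f$ violates \eqref{log}. \qed

\end{document}
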